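\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\ba}{\mathbf a}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Ber}{\operatorname{Ber}}
\addtocounter{section}{-1}

\title{\large\textbf{OPTIMAL DECOUPLING AND A SHARP PHASE TRANSITION\\ FOR THE GINZBURG-LANDAU $\nabla\varphi$ MODELS}}
\author{Claude}
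\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a sprinkled decoupling inequality for uniformly convex gradient Gibbs measures on $\Z^d$, $d\ge3$. Its error term is Gaussian in the sprinkling parameter, has the optimal exponent, and carries no volume factor. We then show that the level sets of these fields have a sharp percolation transition: the thresholds of the strongly subcritical and strongly supercritical regimes coincide. This proves a conjecture stated by Rodriguez in 2016, which was known for the Gaussian free field.
\end{abstract}

\section{Introduction}

The level sets of a massless field form a percolation model whose correlations are not summable. Renormalization arguments for such models rest on decoupling inequalities, in which a small change of level, called sprinkling, buys near independence of distant regions. These inequalities were developed for random interlacements \cite{Sz,PT} and for the Gaussian free field \cite{RS,PR}. Rodriguez \cite{Ro} obtained them for convex gradient interface models, and deduced that the level sets are well behaved at very high and very low levels. In this article we find the optimal form of his inequality, and we extend the good behaviour to every level but the critical one.

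Let $\mu$ be the gradient Gibbs measure on $\Z^d$, $d\ge 3$, with zero tilt. The main example is given formally by
\begin{equation}\label{model}
d\mu(\varphi)\propto \exp\Big\{-\sum_{|x-y|_1=1}V(\varphi_x-\varphi_y)\Big\}\,d\varphi,\qquad V\in C^2\text{ even},\quad 0<c\le V''\le C.
\end{equation}
Many-body interactions are also allowed, see Section \ref{S1}. Let $S,S'$ be finite sets at distance $r\ge1$. Let $F$ be an increasing function of the field in $S$ and $G$ any function of the field in $S'$, both with values in $[0,1]$. Our first result, Theorem \ref{T:dec}, gives
\begin{equation}\label{intro1}
\E[F(\varphi)G(\varphi)]\le \E[F(\varphi+\eps)]\,\E[G(\varphi)]+\exp\Big\{-c\,\eps^2\max\Big(r^{d-2},\frac{r^{2(d-2)}}{\capa(S')}\Big)\Big\}.
\end{equation}
For comparison, take two boxes of radius $L\le r$. The error in \cite[Theorem 2.1]{Ro} is small only if $\eps(r/L)^{d-2}\ge cL^{(d+1)/2}$. The error in \cite[Theorem 4.6]{Ro} is $Ce^{-L^\alpha}$, for an unspecified $\alpha>0$, provided $r/L$ exceeds a large power of $1/\eps$. The error in \eqref{intro1} is $\exp\{-c\eps^2(r/L)^{2(d-2)}L^{d-2}\}$, with no restriction. For the free field, Popov and R\'ath \cite{PR} obtained $e^{-c\eps^2r^{d-2}}$ multiplied by a factor that grows with the sets. Muirhead \cite{Mu1} obtained $C\eps^{-2}r^{2-d}$ with no such factor, as a case of a general Gaussian inequality.

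Our second result concerns the sets $E^{\geqslant h}=\{x:\varphi_x\ge h\}$. Three parameters are attached to them in \cite{Ro}: the percolation threshold $h_*$, the level $h_+$ above which connection probabilities decay stretched exponentially, and the level $h_-$ below which large clusters exist and are locally unique with very high probability. Their equality is conjectured there. Theorem \ref{T:sharp} shows that, for every $V$ as in \eqref{model} and every $d\ge3$,
\begin{equation}\label{intro2}
h_-=h_*=h_+ .
\end{equation}
For the free field, \eqref{intro2} is a theorem of Duminil-Copin, Goswami, Rodriguez and Severo \cite{DGRS}. Severo \cite{Se} treated smooth Gaussian fields with summable correlations. Muirhead \cite{Mu2} proved the subcritical half for Gaussian fields with a finite-range decomposition. See \cite{CMN} for the present status of the Gaussian problem. To our knowledge, neither equality in \eqref{intro2} was known for a non-quadratic $V$.

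Let us describe the proofs. The Langevin dynamics, run from time $-\infty$, expresses $\varphi$ as a function of independent Brownian motions, one per site. This function is increasing and Lipschitz, with Lipschitz constants governed by heat kernel bounds (compare \cite{FS,AD}). Thus the FKG inequality and Gaussian isoperimetry both apply, although $\varphi$ is not Gaussian. To prove \eqref{intro1} we apply concentration to a single variable, the level at which an increasing event starts to occur. This variable was used for Gaussian decoupling in \cite{Mu1}.

For \eqref{intro2} we keep the overall plan of \cite{DGRS}. If the parameters differ, there is an interval of levels at which neither connection nor disconnection is very unlikely. On that interval the field can be compared with a finite-range model, for which no such interval exists. The comparison in \cite{DGRS} uses a decomposition of the free field into independent pieces and a multi-scale bridging construction. We need neither. Their role is played by Lemma \ref{L:glue}, a short combination of the FKG inequality with isoperimetry. The use of isoperimetry in place of Russo's formula comes from \cite{DM,Mu2}. The finite-range model is handled by adapting the arguments of Duminil-Copin, Raoufi and Tassion \cite{DRT} and of Diskin, Easo, Ramanan Radhakrishnan, Sudakov and Tassion \cite{DERST}.

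Section \ref{S1} constructs the field from the noise, and Section \ref{S2} proves the decoupling inequality. Section \ref{S3} states the result on level sets and splits it into three propositions. The first of them is proved in Sections \ref{S4} and \ref{S5}, the other two in Section \ref{S6}.

The letters $c,C$ denote positive constants whose values may change. They depend on the model and, from Section \ref{S3} on, also on the levels and other quantities that have been fixed. They never depend on a scale that is still free to grow.

\section{Preliminaries}\label{S1}

Distances and diameters are taken in the sup-norm $|\cdot|$. We write $B(U,r)$ for the set of sites within distance $r$ of a site or set $U$, and put $B_r=B(0,r)$ and $\partial B(x,r)=\{y:|y-x|=r\}$. Paths, clusters and adjacency refer to the nearest-neighbour graph. The prefix $*$ refers to the graph in which sites at distance one are joined. The exterior boundary of a finite set consists of the sites adjacent to it that can be joined to infinity without meeting it. We will use that
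\begin{equation}\label{bdry}
\text{the exterior boundary of a finite connected set is $*$-connected,}
\end{equation}
see \cite{Ti}.

Fix a finite generating set $\Gamma=-\Gamma\subset\Z^d\setminus\{0\}$, and write $x\sim y$ if $x-y\in\Gamma$. The formal Hamiltonian $H$ is the sum of all translates of an even $C^2$ function of finitely many coordinates, which is unchanged when a constant is added to the field. We assume that, for some $c_0\ge1$ and all $x\ne y$,
\begin{equation}\label{ell}
-\partial_x\partial_yH\in[c_0^{-1},c_0]\ \text{ if }x\sim y,\qquad \partial_x\partial_yH=0\ \text{ otherwise}.
\end{equation}
This covers \eqref{model} and the whole class in \cite[Section 1]{Ro}. For finite $\Lambda$, the measure $\mu_\Lambda^\xi$ fixes the field to be $\xi$ off $\Lambda$. In $\Lambda$ it has density proportional to $e^{-H_\Lambda}$, where $H_\Lambda$ collects the terms of $H$ that involve $\Lambda$.

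Let $g(x,y)\asymp(1+|x-y|)^{2-d}$ be the Green function of simple random walk with steps in $\Gamma$, and let $\mathcal E(\nu)=\sum_{x,y}\nu(x)g(x,y)\nu(y)$. The equilibrium measure of a finite set $S'$ is supported on $S'$, has potential $1$ there, and has mass $\capa(S')$. An \emph{environment} is a family of symmetric jump rates $\ba_t(x,y)\in[c_0^{-1},c_0]$, $x\sim y$. Let $P^\ba_x$ be the law of the corresponding walk $X$, and $g^\ba$ its Green function. Uniformly in $\ba$,
\begin{equation}\label{HK}
P_x^\ba[X_t=y]\le \bar p_t(x,y):=C(1\vee t)^{-d/2}e^{-c|x-y|/(1\vee\sqrt t)},\qquad cg\le g^\ba\le Cg .
\end{equation}
See \cite[Propositions B.3 and B.4]{GOS} and \cite[(3.3)--(3.5)]{Ro}. Summation and integration give, for $L\ge1$,
\begin{equation}\label{HK2}
\int_0^\infty\sum_z\bar p_t(x,z)\bar p_t(y,z)\,dt\le Cg(x,y),\qquad \int_0^\infty\sum_{|z-x|>L}\bar p_t(x,z)^2\,dt\le CL^{2-d}.
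\end{equation}

The \emph{noise} is an i.i.d.\ family $\omega_x=(W(x),Z_x,Z'_x)$, $x\in\Z^d$. Here $W(x)$ is a Brownian motion indexed by $(-\infty,0]$, and $Z_x,Z'_x$ are standard normal variables, the three being independent. The variables $Z,Z'$ are first used in Section \ref{S4}. A Cameron--Martin shift $\omega+f$ adds $f(t,x)\,dt$ to $dW_t(x)$ and constants to $Z_x,Z'_x$; its $L^2$-norm is denoted by $\|f\|$. A variable $T(\omega)$ is \emph{increasing} if $T(\omega+f)\ge T(\omega)$ a.s.\ for each $f\ge0$. It is \emph{$\sigma$-Lipschitz} if $|T(\omega+f)-T(\omega)|\le\sigma\|f\|$ a.s.\ for each $f$.

Increasing events are positively correlated (FKG). By Gaussian isoperimetry \cite{Le}, a $\sigma$-Lipschitz variable has the law of a nondecreasing $\sigma$-Lipschitz function of one standard normal variable. Both facts follow from their finite-dimensional versions, by conditioning on finitely many increments and using martingale convergence. They remain valid conditionally on the noise at any set of sites. In particular, if $T$ is $\sigma$-Lipschitz and $\widetilde T$ is an independent copy, then for $t>0$ and $\delta\in(0,1]$,
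\begin{gather}
\P[|T-\E T|\ge t]\le 2e^{-t^2/2\sigma^2},\qquad \P[T-\widetilde T\ge t]\le e^{-t^2/4\sigma^2},\label{conc}\\
\P[-\delta\le T<0]\ge c(\sigma)\,\delta\,\P[T\ge0]\,\P[T<0].\label{iso}
\end{gather}

The measure $\mu^\xi_\Lambda$ is invariant for the Langevin dynamics
\[
d\Phi_t(x)=-\partial_xH(\Phi_t)\,dt+\sqrt2\,dW_t(x)\quad(x\in\Lambda),\qquad \Phi_t=\xi\text{ off }\Lambda .
\]
Let $u$ be the difference of two solutions, driven by $\omega+f$ and $\omega$. By \eqref{ell} and $\sum_y\partial_x\partial_yH=0$, there is an environment, obtained by integrating $-\partial_x\partial_yH$ between the two solutions, such that
\begin{equation}\label{heat}
\partial_tu_t(x)=\sum_{y\sim x}\ba_t(x,y)(u_t(y)-u_t(x))+\sqrt2f(t,x),\qquad x\in\Lambda .
\end{equation}
Since $\Lambda$ is finite, the initial condition is forgotten exponentially fast. Starting at time $-\infty$ therefore defines a stationary solution $\Phi^{\Lambda,\xi}_t(\omega)$, $t\le0$, whose law at each time is $\mu_\Lambda^\xi$. Let $\tau_\Lambda$ be the exit time from $\Lambda$. Solving \eqref{heat} gives
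\begin{equation}\label{var}
\Phi_0^{\Lambda,\xi'}(\omega+f)(x)-\Phi_0^{\Lambda,\xi}(\omega)(x)=E^{\ba}_x\Big[(\xi'-\xi)(X_{\tau_\Lambda})+\sqrt2\int_0^{\tau_\Lambda}f(-t,X_t)\,dt\Big],
\end{equation}
where $\ba$ is now the time-reversed environment, extended arbitrarily outside $\Lambda$. Hence $\Phi_0^{\Lambda,\xi}(x)$ is increasing, and the shift by $f$ changes it by at most
\[
\mathcal Pf(x):=\sqrt2\int_0^\infty\sum_y\bar p_t(x,y)|f(-t,y)|\,dt .
\]
By Cauchy--Schwarz and \eqref{HK2},
\begin{equation}\label{lip}
\langle\nu,\mathcal Pf\rangle\le C\mathcal E(\nu)^{1/2}\|f\|\qquad\text{for all }\nu\ge0 .
\end{equation}

\begin{lem}\label{L:limit}
For each $x$, $\Phi^{\Lambda,0}_0(x)$ converges in $L^2$ to a limit $\varphi_x$ as $\Lambda\nearrow\Z^d$.
\end{lem}

\begin{proof}
Let $\Lambda,\Lambda'\supset B_{4N}$ and $u_t=\Phi_t^{\Lambda,0}-\Phi_t^{\Lambda',0}$. This process is stationary, and it is centered because $H$ is even. By \eqref{conc} and \eqref{lip}, $\E u_t(x)^2\le C$, and the average of $u_t$ over a box of side $\ell$ has variance at most $C\ell^{2-d}$. Take a $C/N$-Lipschitz cutoff $\eta$ equal to $1$ on $B_{3N}$ and to $0$ off $B_{4N}$. As $\E\sum\eta^2u_t^2$ does not depend on $t$, summation by parts in \eqref{heat} gives
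\[
\E\sum_{x\sim y}\ba_t(x,y)\big((\eta u_t)(x)-(\eta u_t)(y)\big)^2=\E\sum_{x\sim y}\ba_t(x,y)u_t(x)u_t(y)(\eta(x)-\eta(y))^2\le CN^{d-2}.
\]
The Poincar\'e inequality in boxes of side $\lfloor\sqrt N\rfloor$ now yields $\sum_{y\in B_N}\E u_t(y)^2\le CN^{d-1/2}$. Solve \eqref{heat} in $B_N$ from time $-T$, where $T=N^{2-1/(4d)}$. For $x\in B_{N/2}$, \eqref{HK} bounds the contributions of the initial and lateral values, and we get
\[
\E|u_0(x)|\le CT^{-d/2}N^{d-1/4}+CTN^de^{-cN/\sqrt T}\le CN^{-1/8}.
\]
Thus the family is Cauchy in $L^1$, and also in $L^2$ by \eqref{conc}.
\end{proof}

Let $\mu$ be the law of $\varphi$. By the lemma it is the only limit point of the measures $\mu^0_\Lambda$, so it is the measure studied in \cite{Ro}. It is a Gibbs measure. The map $\omega\mapsto\varphi$ commutes with translations and with the lattice symmetries of $H$. In particular, the translation invariance assumed in \cite[Section 4]{Ro} always holds. Each $\varphi_x$ is increasing, and the shift by $f$ changes it by at most $\mathcal Pf(x)$. So it is $c_1$-Lipschitz for some $c_1\ge1$.

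Call a field $\chi$ \emph{$L$-local} if each $\chi_x$ is an increasing $c_1$-Lipschitz function of the noise in $B(x,L)$. The basic example is
\[
\varphi^L_x=\E[\varphi_x\mid\omega_y,\ y\in B(x,L)].
\]
By \eqref{HK2}, $\varphi_x$ is $CL^{(2-d)/2}$-Lipschitz in the noise outside $B(x,L)$. Hence \eqref{conc} gives
\begin{equation}\label{approx}
\P[|\varphi_x-\varphi_x^L|\ge t]\le2e^{-ct^2L^{d-2}}\le 2e^{-ct^2L}.
\end{equation}

\section{Sprinkling}\label{S2}

For disjoint nonempty finite sets $S,S'$ at distance $r$, put
\[
\sigma^2=r^{2-d}\min\{1,\,r^{2-d}\capa(S')\}.
\]

\begin{thm}\label{T:dec} $(\eps>0)$

\noindent There is $c=c(d,\Gamma,c_0)>0$ such that, for all such $S,S'$, all increasing measurable $F:\R^S\to[0,1]$ and all measurable $G:\R^{S'}\to[0,1]$,
\[
\E[F(\varphi-\eps)]\,\E[G(\varphi)]-e^{-c\eps^2/\sigma^2}\le\E[F(\varphi)G(\varphi)]\le\E[F(\varphi+\eps)]\,\E[G(\varphi)]+e^{-c\eps^2/\sigma^2}.
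\]
\end{thm}

\begin{remark}
The exponent is optimal. Take the free field, $S=\{x\}$, $\operatorname{diam}S'\le r$ and $\eps\le1$. The variable $m=\E[\varphi_x\mid\varphi|_{S'}]$ has variance
\[
\sum_yP_x[\text{the walk enters $S'$ at }y]\,g(y,x)\asymp r^{2(2-d)}\capa(S')\asymp\sigma^2,
\]
and $\zeta=\varphi_x-m$ is an independent Gaussian variable with variance of order one. For $F=1\{\varphi_x\ge0\}$ and $G=1\{m\ge2\eps\}$,
\[
\E[FG]-\E[F(\varphi+\eps)]\E[G]\ge\P[-2\eps\le\zeta<-\eps]\,\P[m\ge2\eps]\ge c\eps e^{-C\eps^2/\sigma^2}.
\]
\end{remark}

\begin{proof}[Proof of Theorem \ref{T:dec}]
The lower bound follows from the upper bound applied to $1-F(-\,\cdot)$ and $G(-\,\cdot)$, since $-\varphi$ has law $\mu$. By integrating over the level sets of $F$, we may assume that $F=1_A$ with $A$ increasing and $\emptyset\ne A\ne\R^S$. It suffices to treat $\mu_\Lambda^0$, with $c$ independent of $\Lambda\supset S\cup S'$. Indeed, the marginals on a finite set $U$ converge in total variation, because they are mixtures of the measures $\mu_U^\xi$, which depend continuously on $\xi$.

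Let $\omega,\widetilde\omega,\omega'$ be independent copies of the noise and let $\Lambda'=\Lambda\setminus S'$. Define
\[
\xi(\omega)=\Phi_0^{\Lambda,0}(\omega)|_{(\Lambda')^c},\qquad\Psi(\omega)=\Phi_0^{\Lambda',\xi(\omega)}(\omega'),\qquad T(\omega)=\sup\{s:\Psi(\omega)-s\in A\}.
\]
By the Gibbs property, $\Psi(\omega)$ has law $\mu_\Lambda^0$. Its restriction to $S'$ depends only on $\omega$. We claim that, for fixed $\omega'$, the variable $T$ is $C\sigma$-Lipschitz in $\omega$.

Since $A$ is increasing, a shift of $\omega$ by $f$ changes $T$ by at most the largest change of $\Psi$ on $S$. By \eqref{var}, the change of $\Psi$ at $x\in S$ is at most $\langle\nu,\mathcal Pf\rangle$. Here $\nu(y)=P^\ba_x[X_{\tau_{\Lambda'}}=y]1_{y\in S'}$ for some environment $\ba$. The strong Markov property at $\tau_{\Lambda'}$ and \eqref{HK} give
\[
\sum_y\nu(y)g(y,z)\le Cg^\ba(x,z)\le Cr^{2-d},\qquad z\in S'.
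\]
Integrating against $\nu$ yields $\mathcal E(\nu)\le Cr^{2-d}\nu(S')$. Integrating against the equilibrium measure of $S'$ yields $\nu(S')\le Cr^{2-d}\capa(S')$. Also $\nu(S')\le1$. Hence $\mathcal E(\nu)\le C\sigma^2$ whatever the environment, and \eqref{lip} proves the claim.

By \eqref{conc}, $T(\omega)-T(\widetilde\omega)<\eps$ except with probability $e^{-c\eps^2/\sigma^2}$. When this inequality holds, $\Psi(\omega)\in A$ implies $T(\widetilde\omega)>-\eps$, and so $\Psi(\widetilde\omega)+\eps\in A$. Therefore
\[
\E[1_A(\Psi(\omega))G(\Psi(\omega))]\le\E[1_A(\Psi(\widetilde\omega)+\eps)\,G(\Psi(\omega))]+e^{-c\eps^2/\sigma^2}.
\]
The two factors in the last expectation are independent.
\end{proof}

\section{Level sets}\label{S3}

From now on we assume that $H$ is invariant under permutations and reflections of the coordinate axes, as it is in \eqref{model}. We write $U\lr U'$ if a path of open sites joins $U$ to $U'$, the set of open sites being specified each time.

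\begin{thm}\label{T:sharp}
There is $h_*\in\R$ with the following properties.

\noindent (i) If $h>h_*$, then for all $n\ge2$,
\[
\P[0\lr\partial B_n\text{ in }E^{\geqslant h}]\le\begin{cases}Ce^{-cn},&d\ge4,\\ Ce^{-cn/(\log n)^6},&d=3.\end{cases}
\]
(ii) If $h<h_*$, then with probability at least $1-Ce^{-n^c}$ the set $E^{\geqslant h}\cap B_{2n}$ has a cluster that meets $B(x,n/100)$ for every $x\in B_n$ and contains every path in $E^{\geqslant h}\cap B_n$ of diameter at least $n/100$.
\end{thm}

\begin{remark}
1) Consider the events in (ii) for overlapping boxes whose size is a small multiple of $L$. Their distinguished clusters share long paths, so they are connected. A union bound then gives the existence and uniqueness estimates at scale $L$ that define $h_-$ in \cite[Section 4]{Ro}. Chaining over scales gives an infinite cluster. With (i), this proves \eqref{intro2}. Consequently the results of \cite[Section 4]{Ro} on chemical distance, the quenched invariance principle and heat kernel bounds hold for all $h<h_*$.

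\noindent 2) For $d\ge4$ the rate in (i) is optimal, by FKG along a straight path. We do not obtain the optimal rates in (ii), or in (i) when $d=3$; see \cite{GRS} for the free field. The theorem does not cover the non-convex potentials of \cite[Section 5]{Ro}.
\end{remark}

The proof is found at the end of Section \ref{S6}. Let $K=7d^2$. We consider two conditions on a level $h$, which say that connection and disconnection are not too unlikely:
\begin{align*}
(\mathrm C_h)&\qquad\inf_{n\ge1}\P[B_n\lr\partial B_{3n}\text{ in }E^{\geqslant h}]>0,\\
(\mathrm D_h)&\qquad\P[B_n\nlr\partial B_{n^K}\text{ in }E^{\geqslant h}]\ge e^{-\sqrt n}\quad\text{for all large }n.
\end{align*}

\begin{prop}\label{P:gap}
If $a<b$, then $(\mathrm D_a)$ and $(\mathrm C_b)$ cannot both hold.
\end{prop}

\begin{prop}\label{P:sub}
If $(\mathrm C_a)$ fails, then the bound in (i) holds for every $h>a$.
\end{prop}

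\begin{prop}\label{P:sup}
If $(\mathrm C_a)$ holds and $(\mathrm D_a)$ fails, then the bound in (ii) holds for every $h<a$.
\end{prop}

Condition $(\mathrm C_h)$ will be used through a standard reflection argument, cf.\ \cite{Ce,DGRS}.

\begin{lem}\label{L:two}
Under $(\mathrm C_h)$, for all $n\ge1$ and $|x-y|\le n$,
\[
\P[0\lr\partial B_n\text{ in }E^{\geqslant h}]\ge cn^{-d},\qquad\P[x\lr y\text{ in }E^{\geqslant h}\cap B(x,2n)]\ge cn^{-4d^2}.
\]
\end{lem}

\begin{proof}
The first bound follows from a union bound over $B_n$. By symmetry, some $z\in\partial B_n$ with $z_1=n$ is therefore connected to $0$ in $B_n$ with probability at least $cn^{-2d}$. Reflect in the hyperplane $\{z_1=n\}$ and use FKG. This shows that $0\lr2ne_1$ in $B_n\cup B(2ne_1,n)$ with probability at least $cn^{-4d}$. Now join $x$ to $y$ by at most $d$ axis-parallel segments of even length and at most $d$ single edges, and use FKG again.
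\end{proof}

\section{Comparison with a finite-range model}\label{S4}

For a field $\chi$, let $P_\chi$ be the law of the set of open sites $\{\chi\ge0\}$. The next lemma says that, if local connections and disconnections are affordable, then being pivotal on a coarse scale is controlled by the effect of a small local sprinkling.

\begin{lem}\label{L:glue} $(\chi$ $L$-local, $D\subset\Z^d$ finite, $\delta,\rho\in(0,1])$

\noindent Let $A,A^+,A^-,G^+$ be increasing events and $G^-$ a decreasing event of the open set, such that
\[
A^+\cap G^+\subset A,\qquad A\cap G^-\subset A^- .
\]
Suppose that $A$ depends on finitely many sites, that $G^\pm$ depend only on $D$, and that $P_\chi[G^\pm]\ge\rho$. Then
\[
P_\chi[A^+\setminus A^-]\le\frac C{\rho\delta}\Big(P_{\chi+\delta1_{B(D,2L)}}[A]-P_\chi[A]\Big).
\]
\end{lem}

\begin{proof}
Let $\P'$ denote conditional probability given the noise outside $B(D,L)$, and let $p=\P'[A]$. The events $G^\pm$ are independent of this noise. So FKG gives $p\ge\rho\,\P'[A^+]$ and $1-p\ge\rho\,\P'[(A^-)^c]$. Hence
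\[
\P'[A^+\setminus A^-]\le\rho^{-1}\min\{p,1-p\}\le2\rho^{-1}p(1-p).
\]
The conditioning fixes $\chi$ outside $B(D,2L)$. If $0<p<1$, the variable
\[
T=\sup\{s:A\text{ occurs for }\chi-s1_{B(D,2L)}\}
\]
is a maximum of minima of finitely many $\chi_x$, so it is $c_1$-Lipschitz. For $s\ge0$, the event $A$ occurs for $\chi+s1_{B(D,2L)}$ exactly when $T\ge-s$. By \eqref{iso}, the shift by $\delta$ raises the conditional probability of $A$ by at least $c\delta p(1-p)$. Averaging completes the proof.
\end{proof}

Given an integer $L_0$, our finite-range model is the $L_0$-local field
\[
\widehat\varphi_x=\max\big\{\min\{\varphi_x^{L_0},\,Z_x+L_0\},\ Z'_x-L_0\big\}.
\]
The variables $Z,Z'$ rarely change the field, but they provide finite energy. Let $A_n=\{B_n\lr\partial B_{n^K}\}$.

\begin{prop}\label{P:comp} $(a<b,\ \eps=\min\{b-a,1\}/10)$

\noindent Assume $(\mathrm D_a)$ and $(\mathrm C_b)$. If $L_0$ is large enough, then for $h\in[a+3\eps,b-3\eps]$ and all large $n$,
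\[
P_{\widehat\varphi-h-\eps}[A_n]-e^{-cn}\le P_{\varphi-h}[A_n]\le P_{\widehat\varphi-h+\eps}[A_n]+e^{-cn}.
\]
\end{prop}

\begin{proof}
Let $L_k=2^kL_0$, $\chi^0=\widehat\varphi$, and $\chi^k=\varphi^{L_k}$ for $k\ge1$. Since $\P[\widehat\varphi_x\ne\varphi^{L_0}_x]\le Ce^{-cL_0^2}$, \eqref{approx} gives
\begin{equation}\label{approx2}
\P[|\chi^k_x-\varphi_x|\ge t]\le Ce^{-ct^2L_k},\qquad t\le1,\ k\ge0,
\end{equation}
with constants independent of $L_0$. Take $L_0$ so large that $\sum_k2L_k^{-1/8}\le\eps/2$. Let $k\ge1$ with $L:=L_k\le n/4$, put $\kappa=L^{-1/8}$, and let $\alpha,\beta$ be the fields $\chi^{k-1},\chi^k$ in either order. We will show that
\begin{equation}\label{step}
P_{\alpha-h}[A_n]\le P_{\beta-h+2\kappa}[A_n]\qquad\text{for }h\in[a+2\eps,b-2\eps].
\end{equation}
This suffices. Indeed, iterate \eqref{step} in both directions between $\chi^0$ and $\chi^k$, where $k$ is the largest index with $L_k\le n/4$. By \eqref{approx2}, $|\chi^k-\varphi|\le\eps/2$ on $B_{n^K}$ except with probability $e^{-cn}$.

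To prove \eqref{step}, put $D_x=B(x,(2L)^K)$ and $\delta=\kappa/|B(D_x,2L)|$. Start from the field $\alpha-h$ and go through the sites $x\in B_{n^K}$ one at a time. At $x$, first replace $\alpha_x$ by $\beta_x+\kappa$, and then add $\delta1_{B(D_x,2L)}$. The second operation adds at most $\kappa$ in total at any site, so the final field is at most $\beta-h+2\kappa$ on $B_{n^K}$. It is therefore enough to show that no step decreases the probability of $A_n$. Let $\psi,\psi',\psi''$ be the fields before the step at $x$, after the replacement, and after the addition. All three are $L$-local.

Let $A^+$ and $A^-$ be the events that $A_n$ occurs once all sites of $B(x,2L)$ are made open, respectively closed. These events depend only on the noise outside $B(x,L)$, so they are independent of $(\alpha_x,\beta_x)$. If the replacement destroys $A_n$, then $\alpha_x>\beta_x+\kappa$ and $A^+\setminus A^-$ occurs. By \eqref{approx2},
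\begin{equation}\label{loss}
P_\psi[A_n]-P_{\psi'}[A_n]\le Ce^{-cL^{3/4}}P_{\psi'}[A^+\setminus A^-].
\end{equation}

For $y,z\in B(x,2L)$, let $A_{y,z}$ be the event that $A_n$ occurs once $y$ and $z$ are opened and joined by an extra edge. By considering the first and last visits of a path to $B(x,2L)$, we see that $A^+\subset\bigcup_{y,z}A_{y,z}$. Set
\[
G^+=\{y\lr z\text{ in }D_x\},\qquad G^-=\{B(x,2L)\nlr\partial D_x\}.
\]
Clearly $A_{y,z}\cap G^+\subset A_n$. A path from $B_n$ to $\partial B_{n^K}$ is too long to stay in $D_x$. So on $G^-$ such an open path avoids $B(x,2L)$, that is, $A_n\cap G^-\subset A^-$.

Except with probability $CL^{dK}e^{-cL}$, both $\alpha$ and $\beta$ are within $\eps$ of $\varphi$ on $D_x$. In that case $E^{\geqslant b}\subset\{\psi'\ge0\}\subset E^{\geqslant a}$ on $D_x$. By Lemma \ref{L:two} and $(\mathrm D_a)$, we get $P_{\psi'}[G^\pm]\ge\frac12e^{-\sqrt{2L}}$ if $L_0$ is large. Lemma \ref{L:glue}, summed over $y,z$, now gives
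\[
P_{\psi'}[A^+\setminus A^-]\le CL^{2d}\delta^{-1}e^{\sqrt{2L}}\big(P_{\psi''}[A_n]-P_{\psi'}[A_n]\big).
\]
Here $\delta^{-1}$ is polynomial in $L$. So for large $L_0$ the loss \eqref{loss} is at most $P_{\psi''}[A_n]-P_{\psi'}[A_n]$, which means $P_\psi[A_n]\le P_{\psi''}[A_n]$.
\end{proof}

\section{The finite-range model}\label{S5}

In this section $L_0$ is fixed and $\cO_h=\{\widehat\varphi\ge h\}$.

\begin{prop}\label{P:fr} $(h'<h)$

\noindent At least one of the following bounds holds for all $n$:
\[
\P[0\lr\partial B_n\text{ in }\cO_h]\le Ce^{-cn},\qquad\P[B_n\nlr\infty\text{ in }\cO_{h'}]\le Ce^{-cn}.
\]
\end{prop}

Write $\Ber(\eta)$ for an independent site percolation with parameter $\eta$. We have
\[
\cO_h=\{\varphi^{L_0}\ge h,\ Z\ge h-L_0\}\cup\{Z'\ge h+L_0\}.
\]
So $\cO_{h'}$ stochastically dominates $\cO_h\cup\Ber(4\eta_0)$ for some $\eta_0\in(0,1/8)$. Each set $\cO=\cO_h\cup\Ber(\eta)$, $\eta\le1/2$, is a translation invariant factor of i.i.d.\ site variables and satisfies FKG. Its restrictions to sets at distance more than $2L_0$ are independent. Moreover, $Z_y$ and $Z'_y$ affect only the site $y$, so there is $\tau>0$ with
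\begin{equation}\label{fe}
\P[\cO\cap Y=\emptyset\mid\cO\setminus Y]\ge\tau^{|Y|}\qquad\text{for all finite }Y .
\end{equation}
Proposition \ref{P:fr} follows from the next two lemmas. The first uses the method of \cite{DRT}.

\begin{lem}
Either $\P[0\lr\partial B_n\text{ in }\cO_h]$ decays exponentially, or $\cO_h\cup\Ber(2\eta_0)$ percolates.
\end{lem}

\begin{proof}
For $\eta\in[\eta_0,2\eta_0]$, let $\theta_n(\eta)$ be the probability of $A=\{0\lr\partial B_n\}$ in $\cO_h\cup\Ber(\eta)$. The OSSS inequality \cite{OSSS} states that $\theta_n(1-\theta_n)\le\sum_x\delta_xI_x$. Here $\delta_x$ is the probability that a given algorithm determining $A$ reveals the variables at $x$, and $I_x$ is the probability that resampling them changes $1_A$.

Choose $k$ uniformly in $\{1,\dots,n\}$ and explore the clusters of $\partial B_k$ in $B_n$. The variables at $x$ are revealed only if some site of $B(x,L_0+1)$ lies on $\partial B_k$ or is connected to it. Hence $\delta_x\le Cn^{-1}\sum_{j<n}\theta_j$.

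Next, $I_x$ is at most twice the probability that $A$ fails but would occur if $B(x,L_0)$ were opened. On that event, some assignment of the Bernoulli variables in $B(x,L_0)$ makes one of them pivotal, and every assignment has probability at least $c$. So Russo's formula gives $\sum_xI_x\le C\theta_n'$. Since $1-\theta_n\ge\tau$,
\[
\theta_n'\ge c\,n\,\theta_n\Big/\sum_{j<n}\theta_j .
\]
By \cite[Lemma 3.1]{DRT}, for a bounded convergent sequence of increasing differentiable functions satisfying this inequality on $[\eta_0,2\eta_0]$, either $\theta_n(\eta_0)$ decays exponentially or $\lim_n\theta_n(2\eta_0)>0$.
\end{proof}

The second lemma adapts to finite-range dependence the argument of \cite{DERST} for Bernoulli percolation.

\begin{lem}
If $\cO=\cO_h\cup\Ber(2\eta_0)$ percolates, then $\P[B_n\nlr\infty\text{ in }\cO\cup\Ber(2\eta_0)]\le Ce^{-cn}$, the last Bernoulli percolation being independent of $\cO$.
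\end{lem}

\begin{proof}
Let $r_0=2L_0+2$. Place marks of types $1,2,3$ on the sites, independently, each with probability $\eta$. A mark of type $1$ or $2$ at $y$ opens $B(y,r_0+1)$, and a mark of type $3$ opens $B(y,3r_0)$. For small $\eta$, the set opened by the marks is dominated by $\Ber(2\eta_0)$. To see this, write each mark as a product of independent Bernoulli variables, one for each site of its ball. We fix such an $\eta$.

For finite $S$, let $\cO^S$ be the union of $\cO\setminus S$ and of the balls opened by marks of types $1,2$ located outside $S$. A \emph{touch} is a site of $B(S,r_0+1)$ that lies in an infinite cluster of $\cO^S$. We claim that there is $c>0$ such that, with $t=\lfloor cn\rfloor$,
\begin{equation}\label{touch}
\P[\text{there are at least $t$ touches}]\ge(1-\eta/2)^t\qquad\text{for every finite }S\supset B_n .
\end{equation}

\emph{Step 1: the claim implies the lemma.} Let $\cC$ be the cluster of $B_n$ in the union of $B_n$, $\cO$ and all marked balls. Let $\cK$ be the union of the infinite clusters of $\cO^\emptyset$. Let $\mathsf E$ be the event that $\cC$ is finite and $|\cK\cap B(\cC,3r_0)|\ge t$. For a finite set $U$, the event $\{\cC=U\}$ is independent of $\cO^S$ with $S=B(U,r_0+2)$. The touches of this $S$ belong to $\cK\cap B(U,3r_0)$. Therefore
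\[
\P[\mathsf E]\ge(1-\eta/2)^t\,\P[\cC\text{ is finite}].
\]
Define $\cC'$ like $\cC$, but ignoring the marks of type $3$ located in $\cK$. If $\cC$ is finite, no ball opened by such a mark meets $\cC$ or is adjacent to it. Then $\cC=\cC'$, and $\cK\cap B(\cC',3r_0)$ carries no mark of type $3$. Conditioning on $\cK$ and $\cC'$ gives $\P[\mathsf E]\le(1-\eta)^t$. So $\cC$ is finite with exponentially small probability. If it is infinite, then $B_{n+1}\lr\infty$.

\emph{Step 2: set-up for the claim.} We may assume $\tau\le1-\eta$ in \eqref{fe}. Define $\gamma\in(0,1]$ by $\tau^\gamma=1-\eta$. Choose $\delta$, then $r\ge r_0$, then $m$, so that
\[
\delta^\gamma\le\eta/6,\qquad\P[B_r\nlr\infty\text{ in }\cO]\le\delta^2,\qquad(1-\eta^{2|B_r|})^m\le\eta/6 .
\]
The choice of $r$ is possible by ergodicity. Let $t=\lfloor n/(3r(m+1))\rfloor$. We use the rays $\{se_1+3rje_2:s\ge0\}$, $0\le j\le n/(3r)$. There are at least $(m+1)t$ of them. They start in $S$, and their $r$-neighbourhoods are disjoint.

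Fix $N$ much larger than the diameter of $S$. We grow a set $U$ disjoint from $S$, starting with $U=U_0:=\Z^d\setminus B_N$. Every site of $U\setminus U_0$ will be connected to $U_0$ in $\cO^S$. The set $\cO$ and the marks of type $1$ will have been revealed only in $B(U\setminus U_0,1)$. Each round uses $m$ new rays, and marks of type $2$ are revealed only within distance $r$ of used rays. We stop as soon as $|U\cap B(S,r_0+1)|\ge t$.

We show below that, given the past, a round succeeds with probability at least $1-\eta/2$, and that a successful round adds to $U$ a site adjacent to $S$. At most $t$ rounds are needed, so \eqref{touch} follows on letting $N\to\infty$.

\emph{Step 3: one round.} Put $U^+=B(U,r_0)\setminus S$ and $\cW=\Z^d\setminus(S\cup U^+)$. The set $\cO\cap\cW$ is independent of the past. For connected $D\subset\cW$, let $\cC(D)$ be the cluster of $D$ in $(\cO\cup D)\cap\cW$. In the following two definitions, $U$ is frozen and probabilities refer to the unconditioned law of $\cO$.
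\begin{itemize}
\item $D$ is \emph{inner} if $\cC(D)$ is adjacent to $S$ with probability at least $1-\delta$.
\item $D$ is \emph{outer} if $D$ is adjacent to $U^+$, or if $\cC(D)$ is adjacent to $\cO\cap U^+$ with probability at least $1-\delta$.
\end{itemize}
Both properties pass to larger connected sets.

For $v\in\cW$, let $D_v$ be the component of $v$ in $B(v,r)\cap\cW$. Then $D_v$ is inner or outer. Indeed, if $B(v,r)\not\subset\cW$, then $D_v$ is adjacent to $S$ or to $U^+$. Otherwise, with probability at least $1-\delta^2$, an open path from $B(v,r)$ leaves the finite set $\cW$, and then one of the two increasing events above occurs. By FKG, one of them has probability at least $1-\delta$.

On each ray, consider the site that follows its last visit to $S$. Since we have not stopped, this site lies in $U^+$ for fewer than $t$ rays. So we can choose $m$ unused rays for which it lies in $\cW$. Follow such a ray from that site until just before it enters $U^+$. The set $D_v$ is inner at the first site and outer at the last one. Hence there are equal or consecutive sites $v,v'$ such that $D=D_v\cup D_{v'}$ is both inner and outer.

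This gives $m$ disjoint sets of size at most $2|B_r|$. Reveal their marks of type $2$. Except with probability $\eta/6$, one of these sets is marked at every site. Take the first such $D$ and explore $\cC(D)$, which is contained in $\cO^S$. Except with probability $\delta\le\eta/6$, it is adjacent to $S$.

It remains to connect $\cC(D)$ to $U$. If $D$ is adjacent to $U^+$, one of its marked balls meets $U$. Otherwise, let $Y$ be the set of sites of $U^+$ adjacent to $\cC(D)$. Since $D$ is outer, \eqref{fe} gives $\E[\tau^{|Y|}]\le\delta$, where the expectation is over $\cO\cap\cW$. The sites of $Y$ are at distance at least $r_0$ from $U$, so their marks of type $1$ have not been revealed. By Jensen's inequality, the probability that none of them is marked is
\[
\E[(1-\eta)^{|Y|}]\le\delta^\gamma\le\eta/6 .
\]
A marked site of $Y$ opens a ball that meets both $U$ and $\cC(D)$. If none of the three exceptions occurs, the round succeeds and we add $\cC(D)$ to $U$.
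\end{proof}

\begin{proof}[Proof of Proposition \ref{P:gap}]
Suppose that both conditions hold, and take $\eps,L_0$ as in Proposition \ref{P:comp}. By Lemma \ref{L:two}, $P_{\varphi-b+3\eps}[A_n]\ge cn^{-dK}$. So $A_n$ has probability at least $cn^{-dK}$ in $\cO_{b-4\eps}$ for large $n$. This excludes the first alternative of Proposition \ref{P:fr} at level $b-4\eps$. The second therefore holds at level $b-5\eps$. By Proposition \ref{P:comp} again, $P_{\varphi-b+6\eps}[A_n]\ge1-Ce^{-cn}$. As $b-6\eps>a$, this contradicts $(\mathrm D_a)$.
\end{proof}

\section{Renormalization and local uniqueness}\label{S6}

We view $R\Z^d$ as a copy of the nearest-neighbour lattice, and attach to its vertex $x$ the \emph{cell} $x+\{0,\dots,R-1\}^d$. The following scheme is of the type used in \cite{Sz,RS}.

\begin{lem}\label{L:ren}
There is $\delta_0=\delta_0(d)>0$ such that the following holds for $\eps\in(0,1]$ and $R\ge C(\eps)$. For $x\in R\Z^d$, let $\mathsf B_x$ be an event of probability at most $\delta_0$, determined by the noise in $B(x,20R)$. Call $x$ \emph{bad} if $\mathsf B_x$ occurs or if $|\varphi-\varphi^R|>\eps$ somewhere in $B(x,10R)$, and \emph{good} otherwise. Then a given vertex starts a path of bad vertices of diameter at least $n$ with probability at most $C(R)e^{-n^c}$.
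\end{lem}

\begin{proof}
Let $R_k=100^kR$. Call $x$ \emph{$k$-bad} if $\mathsf B_x$ occurs, or if for some $1\le j\le k$,
\begin{equation}\label{incr}
|\varphi^{R_j}-\varphi^{R_{j-1}}|>2^{-j}\eps
\end{equation}
somewhere in $B(x,10R)$. Almost surely, a bad vertex is $k$-bad for some $k$. By \eqref{approx}, the probability that \eqref{incr} holds somewhere in a given box of radius $20R_j$ is at most $e_j=CR_j^d\exp\{-c\eps^24^{-j}R_{j-1}\}$.

Let $p_k$ be the supremum, over $z\in R_k\Z^d$, of the probability that a $k$-bad path joins $B(z,R_k)$ to $\partial B(z,2R_k)$. This event is determined by the noise in $B(z,22R_k)$. A crossing at scale $k+1$ contains crossings at scale $k$ around a point of $R_k\Z^d\cap\partial B(z,R_{k+1})$ and around a point of $R_k\Z^d\cap\partial B(z,3R_{k+1}/2)$. These points are at distance at least $50R_k$. Hence
\[
p_{k+1}\le C_dp_k^2+e_{k+1},
\]
with $C_d$ depending only on $d$. Choose $\delta_0$ so that $C_dp_0\le1/4$, and $R$ so large that $C_de_j\le\frac142^{-2^j}$ for all $j\ge1$. By induction, $C_dp_k\le\frac122^{-2^k}$. If $n\ge6R_k$, the probability in the statement is at most $p_k+\sum_{j>k}e_j\le C2^{-2^k}$. Take the largest such $k$.
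\end{proof}

\begin{proof}[Proof of Proposition \ref{P:sub}]
Let $\eps\in(0,1]$ and $\theta_n(h)=\P[0\lr\partial B_n\text{ in }E^{\geqslant h}]$. Since $(\mathrm C_a)$ fails, \eqref{approx} provides arbitrarily large $R$ for which the events
\[
\mathsf B_x=\big\{B(x,R)\lr\partial B(x,3R)\text{ in }\{\varphi^R\ge a+\eps\}\big\}
\]
have probability at most $\delta_0$. A path in $E^{\geqslant a+2\eps}$ of diameter at least $6R$ visits only cells of bad vertices. So Lemma \ref{L:ren} gives $\theta_n(a+2\eps)\le Ce^{-n^c}$.

We improve the rate as in \cite{PT,PR}. A path from $0$ to $z\in\partial B_{2n+s}$ contains an arm from $0$ in $B_n$ and an arm from $z$ in $B(z,n)$. These boxes are at distance $s$. By Theorem \ref{T:dec}, for all $h$ and $\eps'>0$,
\[
\theta_{2n+s}(h+\eps')\le|\partial B_{2n+s}|\big(\theta_n(h)^2+e^{-c\eps'^2s^{d-2}}\big).
\]
Set $h_1=a+2\eps$, $h_{k+1}=h_k+\eps/k^2$ and $n_{k+1}=2n_k+\lceil n_k/k^2\rceil$, so that $n_k\asymp2^kn_1$. For a large constant $C'$, the numbers $u_k=C'n_k^d\theta_{n_k}(h_k)$ satisfy
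\[
u_{k+1}\le\tfrac12u_k^2+Cn_k^{2d}\exp\{-c\eps^2k^{-4}(n_k/k^2)^{d-2}\}.
\]
Let $\gamma_k=2^k$ if $d\ge4$, and $\gamma_k=2^k/k^6$ if $d=3$. If $n_1$ is large, then $u_1\le e^{-\gamma_1}$ and the last term is at most $\frac12e^{-\gamma_{k+1}}$ for all $k$. Hence $u_k\le e^{-\gamma_k}$ for all $k$. This gives (i) at level $a+4\eps$, and $\eps$ is arbitrary.
\end{proof}

We turn to the supercritical side, where we first need a finite-size criterion. Given $L$, call a set \emph{dense} in $U$ if it meets $B(w,L)$ for every $w\in U$. The proof below merges clusters by repeated sprinkling, in the spirit of \cite{BT}; see also the last sections of \cite{DERST}.

\begin{lem}\label{L:dense} $(\eps\in(0,1])$

\noindent Suppose that $(\mathrm C_a)$ holds and $(\mathrm D_a)$ fails. Then there are arbitrarily large $L$, and levels $h'=h'(L)\in[a-3\eps,a-2\eps]$, such that with $R=L^K$ the following event $\mathsf G$ has probability at least $1-\delta_0/2$:
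\begin{quote}
$\{\varphi^L\ge h'\}\cap B_{4R}$ has a cluster that is dense in $B_{2R}$, and $\{\varphi^L\ge h'\}\cap B_{5R}$ has at most one cluster that is dense in $B_R$.
\end{quote}
\end{lem}

\begin{proof}
Let $L$ be a large integer at which the inequality in $(\mathrm D_a)$ fails, and write $P_h=P_{\varphi^L-h}$. By \eqref{approx} and Lemma \ref{L:two}, for $h\le a-\eps$, all $x,w$, and $y,z\in B(w,L+1)$,
\begin{equation}\label{inputs}
P_h[B(x,L)\nlr\partial B(x,R)]\le2e^{-\sqrt L},\qquad P_h[y\lr z\text{ in }B(w,6L)]\ge cL^{-4d^2}.
\end{equation}

\emph{Step 1: a differential inequality.} Let $\Lambda$ be $B_{4R}$ or $B_{5R}$. Let $A$ and $A_{y,z}$ be increasing events depending on $\Lambda$, with $A_{y,z}\cap\{y\lr z\text{ in }\Lambda\}\subset A$. Call $w\in B_{3R}$ a \emph{contact} if $A$ fails and $A_{y,z}$ occurs for some $y,z\in B(w,L+1)$. Then, for almost every $h\le a-\eps$,
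\begin{equation}\label{diff}
-\frac d{dh}P_h[A]\ge L^{-6d^2}E_h[\text{number of contacts}].
\end{equation}
To see this, add $\delta1_{B(w,8L)}$ to the field $\varphi^L-h$ successively for all $w\in B_{3R}$. Apply Lemma \ref{L:glue} at each step, with $D=B(w,6L)$, $A^+=A_{y,z}$, $G^+=\{y\lr z\text{ in }D\}$, $A^-=A$ and $G^-$ the sure event. By \eqref{inputs}, the step at $w$ raises the probability of $A$ by at least $c\delta L^{-4d^2-2d}$ times the probability that $w$ is a contact for the current field. The total increase is at most $P_{h-|B_{8L}|\delta}[A]-P_h[A]$. Divide by $\delta$ and let $\delta\downarrow0$. For small $\delta$, every intermediate field has the same open sites in $\Lambda$ as $\varphi^L-h$. As $4d^2+3d<6d^2$, we obtain \eqref{diff}.

\emph{Step 2: existence.} Take $\Lambda=B_{4R}$; in this step clusters are those of the open set in $\Lambda$. Put
\[
J=\lceil\log_2|\Lambda|\rceil+1,\qquad\ell=\lfloor R/J\rfloor,\qquad\Lambda_j=B_{3R-j\ell},\qquad h_j=a-\eps-j\eps/J\qquad(0\le j\le J).
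\]
Call a set \emph{$j$-large} if it has diameter at least $R/2$, and either has at least $2^j$ sites or is dense in $B_{2R}$. Let $A(x,j)$ be the event that $B(x,L)$ meets a $j$-large cluster, and let $q_j=\max_{x\in\Lambda_j}P_{h_j}[A(x,j)^c]$. By \eqref{inputs}, $q_0\le2e^{-\sqrt L}$.

Fix $x\in\Lambda_{j+1}$ and take $A=A(x,j+1)$. Let $A_{y,z}$ be the event that $y,z$ are open and the union of their clusters is $(j+1)$-large and meets $B(x,L)$. We claim that there are at least $\ell/2$ contacts whenever $A$ fails and $A(w,j)$ holds for all $w\in\Lambda_j$.

In that situation, let $\cC$ be a $j$-large cluster meeting $B(x,L)$. It is not dense in $B_{2R}$, so it misses $B(x',L)$ for some $x'\in B_{2R}\subset\Lambda_{j+1}$. Let $\cC'\ne\cC$ be a $j$-large cluster meeting $B(x',L)$. For each $w\in\Lambda_j$, the box $B(w,L)$ meets $\cC$ or another $j$-large cluster. So every path in $\Lambda_j$ from $\cC$ to $\cC'$ contains a site $w$ such that $B(w,L+1)$ meets both $\cC$ and another $j$-large cluster. The union of these two clusters is $(j+1)$-large, so $w$ is a contact.

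Now $\cC$ contains a path from $B(x,L)$ to $\partial B(x,\ell)$ inside $\Lambda_j$. It therefore meets at least $\ell/2$ parallel sections $\{w\in\Lambda_j:w_i=s\}$, and the same holds for $\cC'$. Suppose there were fewer than $\ell/2$ contacts. Then some section without contacts would meet $\cC$, and another would meet $\cC'$. A section without contacts in a third direction would meet both of these. This gives a path from $\cC$ to $\cC'$ without contacts, a contradiction. The claim follows.

Put $\lambda=\ell L^{-6d^2}/2$. By the claim and \eqref{diff}, the nondecreasing function $v(h)=P_h[A^c]-|\Lambda|q_j$ satisfies $v'\ge\lambda v$ almost everywhere on $[h_{j+1},h_j]$. Since $v\le1$, we get $v(h_{j+1})\le e^{-\lambda\eps/J}$. As $K=7d^2$ and $J\le C\log L$, we have $\lambda\eps/J\ge\sqrt L$. Therefore
\[
q_{j+1}\le|\Lambda|q_j+e^{-\sqrt L},\qquad\text{and so}\qquad q_J\le2(|\Lambda|+1)^Je^{-\sqrt L}\le2e^{C(\log L)^2-\sqrt L}.
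\]
A $J$-large cluster must be dense in $B_{2R}$, because $2^J>|\Lambda|$. So at every level $h\le a-2\eps$ such a cluster exists with probability at least $1-q_J$, which tends to $1$.

\emph{Step 3: uniqueness.} Take $\Lambda=B_{5R}$. For $x,x'\in B_L$, let $A=\{x\lr x'\}$ and $A_{y,z}=\{x\lr y,\ z\lr x'\}$, with all connections in $\Lambda$. If $x$ and $x'$ lie in distinct clusters that are both dense in $B_R$, then every $w\in B_R$ is a contact. Integrating \eqref{diff} and summing over $x,x'$ gives
\[
\int_{a-3\eps}^{a-2\eps}P_h[\text{two clusters in $\Lambda$ are dense in }B_R]\,dh\le|B_L|^2L^{6d^2}/|B_R| .
\]
The right-hand side tends to $0$, so a suitable level $h'$ exists when $L$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:sup}]
Let $h<a$, $\eps=\min\{1,(a-h)/6\}$ and $h_1=a-5\eps>h$. Take $L,R,h'$ from Lemma \ref{L:dense}. Let $\mathsf B_x$ be the event that the translate of $\mathsf G$ to $x$ fails, or that $|\varphi^L-\varphi^R|>\eps$ or $|\varphi^R|>M-1$ somewhere in $B(x,10R)$. We fix $L$ large, and then $M>|h|+|h_1|$ large, so that Lemma \ref{L:ren} applies and $R$ exceeds the range of the interaction.

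If $x$ is good, then $|\varphi|\le M$ and $|\varphi-\varphi^L|\le2\eps$ on $B(x,10R)$. Moreover $\mathsf G$ provides a connected set $\cC_x\subset E^{\geqslant h_1}\cap B(x,4R)$ that is dense in $B(x,2R)$, and so meets the cell of $x$. If $x,x'$ are good $*$-neighbours in $R\Z^d$, then $\cC_x$ and $\cC_{x'}$ both lie in $B(x,5R)$ and are dense in $B(x,R)$. By the uniqueness in $\mathsf G$, they are connected in $E^{\geqslant h_1}\cap B(x,5R)$.

\emph{Step 1: a cluster at level $h_1$ that comes close to every long path.} Let $n$ be large. By Lemma \ref{L:ren}, with probability at least $1-Ce^{-n^c}$, every cluster of bad vertices that meets $B_{2n}$ has diameter less than $\sqrt n$. Assume this, and fill these clusters by adding the vertices that they separate from infinity. Two filled clusters are either nested, or disjoint and non-adjacent. Call a vertex of $R\Z^d\cap B_{3n/2}$ \emph{free} if it lies in none of them. Free vertices are good, and every path of $R\Z^d\cap B_{3n/2}$ with diameter at least $\sqrt n$ contains one.

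Join two free vertices by a path of $R\Z^d\cap B_{3n/2}$. Replace each passage through a maximal filled cluster by a detour along its exterior boundary. This boundary consists of good vertices and is $*$-connected by \eqref{bdry}. It follows that all the sets $\cC_x$, for $x$ free, lie in one cluster of $E^{\geqslant h_1}\cap B_{2n}$.

Given a cluster $\cK$ of $E^{\geqslant h_1}\cap B_{2n}$, call the cell of $x\in R\Z^d\cap B_{3n/2}$ a \emph{$\cK$-cell} if it meets $\cK$ and $|\varphi|\le M$ on $B(x,10R)$. Let $\mathsf H$ be the event that, for some such $\cK$, every path in $B_{5n/4}$ of diameter at least $2\sqrt n$ visits a $\cK$-cell. We have shown that $\P[\mathsf H]\ge1-Ce^{-n^c}$. On $\mathsf H$, the set $\cK$ meets $B(x,n/100)$ for every $x\in B_n$.

\emph{Step 2: long paths at level $h$ join it.} Let $\mathcal F$ be generated by the set $U=\{y\in B_{2n}:-M\le\varphi_y<h_1\}$ and by the values of $\varphi$ off $U$. The event $\mathsf H$, a choice of $\cK$, and the $\cK$-cells are all $\mathcal F$-measurable. Let $Q$ be a $\cK$-cell. Its sites outside $U$ satisfy $\varphi\ge h_1$. Given $\mathcal F$ and the field outside $Q$, the field on $U\cap Q$ has a density on $[-M,h_1)^{U\cap Q}$ proportional to $e^{-H_Q}$. Here $H_Q$ is bounded, because it only involves sites where $|\varphi|\le M$. So $Q\subset E^{\geqslant h}$ with conditional probability at least some $\kappa>0$ independent of $n$.

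Condition on $\mathcal F$, on the event $\mathsf H$, and fix $y\in B_n$. Explore the cluster of $y$ in $E^{\geqslant h}\cap B_{2n}$ cell by cell. First reveal the field in the cell containing $y$. Then repeatedly reveal it in a new cell containing a site of $B_{2n}$ adjacent to the part of the cluster found so far. Each time a $\cK$-cell is revealed, it is entirely open with conditional probability at least $\kappa$, and in that case $y$ is connected to $\cK$.

If $y$ lies on a path in $E^{\geqslant h}\cap B_n$ of diameter at least $n/100$, this path visits at least $c\sqrt n$ distinct $\cK$-cells, and all of them are revealed. So the conditional probability that this happens while $y$ is not connected to $\cK$ is at most $(1-\kappa)^{c\sqrt n}$. By a union bound over $y$, the cluster of $E^{\geqslant h}\cap B_{2n}$ containing $\cK$ has the properties in (ii), with the required probability.
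\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sharp}]
Let $h_*=\sup\{h:(\mathrm C_h)\text{ holds}\}$. To see that $h_*$ is finite, apply Lemma \ref{L:ren} with $\eps=1$ and $\mathsf B_x=\{\max_{B(x,10R)}|\varphi^R|>M-1\}$, for $M$ large. A site with $|\varphi|>M$ makes every vertex within distance $10R$ bad. So, with probability tending to one, $\{|\varphi|>M\}$ contains no $*$-path of diameter at least $n$ in $B_{3n}$. Thus $(\mathrm C_{M+1})$ fails. Also $(\mathrm C_{-M})$ holds. Indeed, if $B_n\nlr\partial B_{3n}$ in $E^{\geqslant-M}$, then by \eqref{bdry} the exterior boundary of the cluster of $B_{n-1}$ in $E^{\geqslant-M}\cup B_{n-1}$ contains such a $*$-path.

If $h>h_*$, then $(\mathrm C_a)$ fails for $a\in(h_*,h)$, and Proposition \ref{P:sub} gives (i). If $h<h_*$, choose $h<a<b<h_*$. Then $(\mathrm C_a)$ and $(\mathrm C_b)$ hold, so $(\mathrm D_a)$ fails by Proposition \ref{P:gap}. Proposition \ref{P:sup} gives (ii).
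\end{proof}

\end{document}
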